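# How close to exponential is the number of vectors needed to compute p-summing norms?

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$, $p\ne2$. We prove that $\exp(n^{1-o(1)})$ vectors are necessary to compute the $p$-summing norm of operators of rank $n$ up to a constant. It is known that $16^n$ vectors suffice, so the exponent $1$ is best possible. The same growth is obtained for the uniformity function of the uniform approximation property of $L_p$. For $(p,q)$-summing norms with $1<q<p$, $q\neq2$ and $\frac1r=\frac1q-\frac1p$, we show that the exponent in the bound $n^{r/2}$ of Defant and Junge has the right order as $r\to\infty$, up to a factor $\log\log r$.

## Introduction

Given $1\le q\le p<\infty$, Figiel asked how fast a sequence $k_n$ has to grow if

$$\pi_{pq}(T)\le c\,\pi_{pq}^{k_n}(T)\qquad\text{for all $T$ of rank at most $n$,}\tag{$*$}$$

with $c$ independent of $n$ and $T$.

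The choice $k_n=16^n$ always works [DJ1]. For $p=q=2$ one can take $k_n=n$, by Tomczak-Jaegermann's theorem [TJ1]. For $p=q=1$ exponential growth is necessary, by an example of Figiel and Pełczyński [TJ2, p. 184]. Defant and Junge [DJ2] proved that the growth is polynomial whenever $q<p$. If $\frac1r=\frac1q-\frac1p$ and $r>2$, their bound is $k_n=[n^{r/2}]$. Polynomial bounds also hold for $p=q$ when the domain is $n$-dimensional [JS]. See [PT] for recent results in that setting, and [S] for inclusions between sequence spaces.

This leaves the $p$-summing norms with $1<p<\infty$, $p\ne2$. Johnson and Schechtman [JS] deduced from a theorem of Bourgain [B] that here $k_n$ grows faster than every power of $n$. Our main result closes the gap to the exponential upper bound, up to a factor $n^{o(1)}$ in $\log k_n$. Put

$$\varepsilon_n=\exp\big(-\tfrac12\sqrt{\log n}\,\big),\qquad N_c(n)=\exp\Big(n\,\exp\big(-c\sqrt{\log n}\,\log\log n\big)\Big).$$

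**Theorem 1.** *Let $1<p<\infty$, $p\neq2$. There is $c=c(p)$ such that for every sufficiently large $n$ some operator $T\neq0$ of rank at most $n$ satisfies*

$$\pi_p^k(T)\le2\varepsilon_n\,\pi_p(T)\qquad\text{for all }k\le N_c(n).$$

*In particular, $(*)$ with $q=p$ forces $k_n\ge\exp(n^{1-o(1)})$.*

Bourgain's theorem concerns the uniform approximation property. Let $k_p(n,K)$ be the least $k$ such that every subspace of $L_p$ of dimension at most $n$ is fixed pointwise by an operator on $L_p$ of norm at most $K$ and rank at most $k$. For $K>1$ one has $k_p(n,K)\le(Cn)^{Cn}$ with $C=C(p,K)$ [PR]. Bourgain obtained an exponential upper estimate, excluded a polynomial one, and left the true behaviour open, even for translation invariant subspaces.

**Theorem 2.** *Let $1<p<\infty$, $p\neq2$. There is $c=c(p)$ such that for all sufficiently large $n$*

$$k_p(n,K)\ge N_c(n)\qquad\text{whenever }1\le K\le(2\varepsilon_n)^{-1}.$$

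*Consequently, for every fixed $K>1$,*

$$\lim_{n\to\infty}\frac{\log\log k_p(n,K)}{\log n}=1 .$$

For fixed $q>1$, the exponents given by the examples in [DJ2] stay bounded as $p$ decreases to $q$, whereas the upper exponent $r/2$ tends to infinity. The upper exponent is nearly the correct one.

**Theorem 3.** *Let $1<q<p<\infty$, $q\ne2$, and $\frac1r=\frac1q-\frac1p$ with $r\ge16$. Every sequence satisfying $(*)$ has*

$$\liminf_{n\to\infty}k_n\,n^{-\alpha}>0,\qquad\text{where }\alpha=c_q\,\frac{r}{\log\log r}$$

*and $c_q>0$ depends only on $q$.*

All examples come from low rank approximations of the identity in the nuclear norm $\nu$. Recall that the identity of $\ell_p^N$ has nuclear norm $N$.

**Theorem 4.** *Let $1<p<\infty$, $p\neq2$. There is $c=c(p)$ with the following property. For every sufficiently large $n$ there are $N\ge N_c(n)$ and a positive semidefinite $N\times N$ matrix $P$ with unit diagonal and rank at most $n$ such that*

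$$\nu(P-Id:\ell_p^N\to\ell_p^N)\le\varepsilon_nN,\qquad\pi_p(P-Id:\ell_{p'}^N\to\ell_\infty^N)\le\varepsilon_nN^{1/p}.$$

For $p=2$ the first inequality would force $n\ge(1-\varepsilon_n)N$.

As in [B] and [JS], we work on a finite Cantor group and average over translations. Our group is a space of polynomials over a finite field. In Section 1 we show that a bounded convolution kernel is small, in a suitable sense, on the nonzero polynomials that vanish on a random hyperplane. In Section 2 we replace the hyperplanes by affine subspaces of bounded dimension, whose number is only slightly larger than the dimension of the group. This second step produces the exponent $1$. Section 3 contains the operators.

Several ingredients have well-known origins. Lemma 1.1 is a finite version of the square function argument used by Fefferman for the ball multiplier [F]. Recovering a polynomial along curves comes from the local decoding of Reed–Muller codes [BF]. Small families of affine subspaces occur in low degree testing [MR]. Lemma 1.2 is the concatenation familiar from small-bias sets [NN], and the use of traces goes back to Enflo [E].

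## Preliminaries

Scalars may be real or complex. For $T:X\to Y$, the number $\pi_{pq}^k(T)$ is the supremum of $(\sum_1^k\|Tx_i\|^p)^{1/p}$ over all $x_1,\dots,x_k$ such that $\|\sum a_ix_i\|\le\|a\|_{q'}$ for all scalars $a_i$. We write $\pi_{pq}=\sup_k\pi_{pq}^k$ and $\pi_p=\pi_{pp}$. For an operator $Z$ on $\ell_p^N$,

$$\nu(Z)=\sup\{|\operatorname{tr}(ZA)|:\ \|A:\ell_p^N\to\ell_p^N\|\le1\}.$$

Fix $1<p<\infty$, $p\ne2$, and put

$$\beta=\Big|\frac12-\frac1p\Big|,\qquad d=\lceil2/\beta\rceil .$$

The constants $C,C_0,C_1,\dots$ depend only on $p$.

A *group* is a finite vector space over $\mathbb F_2$, so its characters take the values $\pm1$. All finite fields have characteristic $2$. We often use the fact that a polynomial of degree at most $D$ which vanishes on a product of sets of size greater than $D$ is zero.

For a scalar function $\kappa$ on a group $G$, let $\|\kappa\|$ be the norm of the matrix $(\kappa(x+y))_{x,y\in G}$ on $\ell_p(G)$. The matrix is symmetric, so its norm on $\ell_{p'}(G)$ is the same. If $\rho:G\to G'$ is a homomorphism and $\rho_*\kappa(y)=\sum_{\rho x=y}\kappa(x)$, then

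$$\|\rho_*\kappa\|\le\|\kappa\|.\tag1$$

For surjective $\rho$, restrict the convolution to functions that are constant on the cosets of $\ker\rho$. For injective $\rho$, decompose $G'$ into cosets of $\rho(G)$. Every $\rho$ is a composition of these two types.

An *$\varepsilon$-peak* on $G$ is a convex combination $\Phi$ of characters such that

$$\Big|\sum_{x\ne0}\kappa(x)\Phi(x)\Big|\le\varepsilon\|\kappa\|\qquad\text{for all }\kappa .$$

Note that $\Phi(0)=1$. Let $R(M,\varepsilon)$ be the least number of characters in an $\varepsilon$-peak on $\mathbb F_2^M$. The mean of all characters shows that $R(M,0)\le2^M$. By (1), the restriction of an $\varepsilon$-peak to a subgroup is an $\varepsilon$-peak, so $R$ is nondecreasing in $M$.

Given $\kappa$, define for $B\subset G$

$$\omega(B)=\max_\chi\Big|\sum_{x\in B}\kappa(x)\chi(x)\Big|,$$

where $\chi$ runs through the characters. This set function is subadditive on disjoint unions. It need not be monotone. However, the indicator of a subgroup $I$ is a mean of characters, and therefore

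$$\omega(B\cap I)\le\omega(B),\qquad\omega(B\setminus I)\le2\,\omega(B).\tag2$$

## 1. Estimates for convolution kernels

The assumption $p\ne2$ enters through the following lemma.

**Lemma 1.1.** *If $B_1,\dots,B_m$ are distinct cosets of a subgroup $I$ of $G$, then*

$$\sum_{i=1}^m\omega(B_i)\le m^{1-\beta}\|\kappa\| .$$

**Proof.** We may assume $p>2$. Choose characters $\chi_i$ and scalars $\sigma_i$ of modulus one with $\omega(B_i)=\sigma_i\sum_{x\in B_i}\kappa(x)\chi_i(x)$. Put $f_i=\chi_i1_{B_i}$ and $g_i=\sigma_i\chi_i1_I$. With the bilinear pairing,

$$\langle\kappa*f_i,g_i\rangle=\sigma_i\sum_{x\in I,\ y\in B_i}\kappa(x+y)\chi_i(x+y)=|I|\,\omega(B_i).$$

Let $r_i$ be independent random signs. The $f_i$ have disjoint supports, so $\|\sum r_if_i\|_p=(m|I|)^{1/p}$. The $g_i$ are all supported by $I$ and $p'<2$, so $\mathbb E\|\sum r_ig_i\|_{p'}\le m^{1/2}|I|^{1/p'}$. Hence

$$|I|\sum_i\omega(B_i)=\mathbb E\Big\langle\kappa*\sum_ir_if_i,\ \sum_ir_ig_i\Big\rangle\le\|\kappa\|\,m^{1/p+1/2}\,|I| .\qquad\square$$

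Peaks on large groups will be assembled from peaks on smaller ones.

**Lemma 1.2.** *Let $|G|\ge2^M$. Let $I$ be a random subgroup of $G$ which takes at most $b$ values, each of index at most $2^{M'}$. Suppose that $\mathbb E\,\omega(I\setminus\{0\})\le\eta\|\kappa\|$ for every $\kappa$. Then*

$$R(M,\eta+\varepsilon)\le b\,R(M',\varepsilon).$$

**Proof.** Let $\Psi$ be an $\varepsilon$-peak on $\mathbb F_2^{M'}$ with $R(M',\varepsilon)$ characters. For each value of $I$ choose a homomorphism $\rho_I:G\to\mathbb F_2^{M'}$ with kernel $I$. Then $\Phi=\mathbb E\,\Psi\circ\rho_I$ is a convex combination of at most $bR(M',\varepsilon)$ characters, and

$$\sum_{x\ne0}\kappa(x)\Phi(x)=\mathbb E\sum_{x\in I\setminus\{0\}}\kappa(x)+\mathbb E\sum_{y\neq0}(\rho_{I*}\kappa)(y)\Psi(y).$$

By the hypothesis and (1), this has modulus at most $(\eta+\varepsilon)\|\kappa\|$. $\square$

Let $\mathbb K$ be a finite field and $1\le D<|\mathbb K|$. Denote by $\mathcal P$ the additive group of polynomials over $\mathbb K$ of degree at most $D$ in the $d+1$ variables $(u,v)=(u_1,\dots,u_d,v)$. For $\theta=(\theta_0,\dots,\theta_d)\in\mathbb K^{d+1}$ put

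$$L_\theta=v-\theta_0-\theta_1u_1-\dots-\theta_du_d .$$

**Lemma 1.3.** *Let $\rho:G\to\mathcal P$ be a homomorphism and let $\theta$ be uniformly distributed. Then*

$$\mathbb E\,\omega\big(\{x:\ \rho x\ne0,\ L_\theta\text{ divides }\rho x\}\big)\le\frac{(D+1)^{d+1}}{|\mathbb K|}\,\|\kappa\| .$$

**Proof.** Every $g\in\mathcal P$ has a unique expansion

$$g=\sum_{a=0}^Dg_{\theta,a}(u)\,L_\theta^a .$$

The coefficients $g_{\theta,a}$ have degree at most $D$ and depend additively on $g$. Fix $\Sigma\subset\mathbb K$ with $D+1$ elements and enumerate $\Sigma^d$ as $u^{(1)},u^{(2)},\dots$. For $1\le a\le D$, $1\le i\le(D+1)^d$ and $\lambda\in\mathbb K\setminus\{0\}$, let $B(\theta,a,i,\lambda)$ consist of those $x$ for which $g=\rho x$ satisfies

$$g_{\theta,a'}=0\quad(a'<a),\qquad g_{\theta,a}(u^{(i')})=0\quad(i'<i)\tag3$$

and $g_{\theta,a}(u^{(i)})=\lambda$. For fixed $\theta$, these sets partition the set in the statement.

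Let $z=(u^{(i)},\zeta)$ be the unique zero of $L_\theta$ above $u^{(i)}$. Let $J_{z,a}g$ be the part of degree at most $a$ of $g$, written as a polynomial in $(u,v)-z$. In these shifted variables $L_\theta$ is a linear form. Thus (3) implies

$$J_{z,a}g=g_{\theta,a}(u^{(i)})\,L_\theta^a .$$

So $B(\theta,a,i,\lambda)$ is the intersection of the subgroup defined by (3) with the fibre $\{x:J_{z,a}\rho x=\lambda L_\theta^a\}$. By (2),

$$\omega\big(B(\theta,a,i,\lambda)\big)\le\omega\big(\{x:\ J_{z,a}\rho x=\lambda L_\theta^a\}\big).$$

Now fix $a$, $i$ and $\zeta$. There are $|\mathbb K|^d$ values of $\theta$ with $L_\theta(z)=0$. Since $a\geq1$ and $L_\theta$ is monic in $v$, unique factorization shows that different pairs $(\theta,\lambda)$ give different polynomials $\lambda L_\theta^a$. The corresponding nonempty fibres are therefore distinct cosets of $\ker(J_{z,a}\rho)$. Lemma 1.1 and $\beta(d+1)\ge2$ give

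$$\sum_{\theta:\,L_\theta(z)=0}\ \sum_{\lambda\ne0}\omega\big(B(\theta,a,i,\lambda)\big)\le|\mathbb K|^{(d+1)(1-\beta)}\|\kappa\|\le|\mathbb K|^{d-1}\|\kappa\| .$$

Sum over $\zeta\in\mathbb K$, $a$ and $i$, and divide by $|\mathbb K|^{d+1}$. $\square$

Iteration yields a first estimate for $R$. It is sufficient for Theorem 3, and in Section 2 it will be applied to comparatively small groups.

**Proposition 1.4.** *There is $C_1\geq1$ such that for all positive integers $m,j$ with $2^j\ge C_1m$,*

$$R\big(mj,\ C_1m2^{-j}\big)\le2^{\,C_1j\log\log(m+16)} .$$

**Proof.** Let $|\mathbb K|=2^j$, and let $D\ge1$ be minimal with $\binom{D+d+1}{d+1}\ge m$. Then $|\mathcal P|\ge2^{mj}$. Minimality gives $(D+1)^{d+1}\le C_0m$, where $C_0=2^{d+1}(d+1)!$. Taking $C_1\ge2C_0$ ensures $D<|\mathbb K|$.

The multiples of $L_\theta$ in $\mathcal P$ form the kernel of $g\mapsto g_{\theta,0}$. This subgroup has index at most $2^{m'j}$, where

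$$m'=(D+1)^d\le(C_0m)^{d/(d+1)} .$$

Lemmas 1.2 and 1.3 give

$$R\big(mj,\ \varepsilon+C_0m2^{-j}\big)\le2^{(d+1)j}\,R(m'j,\varepsilon).$$

There is $m_0=m_0(p)$ such that $m'\le\min\{m/2,\ m^{1-1/(d+2)}\}$ for $m>m_0$. After at most $C\log\log(m+16)$ applications the parameter is at most $m_0$, and we use $R(m_0j,0)\le2^{m_0j}$. The errors add up to at most $2C_0m2^{-j}$. $\square$

## 2. A small family of affine subspaces

Let $\mathbb F$ be a field with $Q$ elements, and let $s\geq2$ satisfy $s+d+3\le Q$. Put

$$e=s+d+3,\qquad D=\lfloor Q/e\rfloor .$$

Then $D\ge Q/(2e)$, $D(e-1)<Q$ and $D+1\le Q$. In this section $G$ is the group of polynomials over $\mathbb F$ in $s$ variables of degree at most $D$, and $\|\kappa\|\le1$.

For a set $Z$ of points with coordinates in an algebraic closure of $\mathbb F$, let $I(Z)$ be the subgroup of those $f\in G$ which vanish on $Z$. Define

$$w(Z,Z')=\omega\big(I(Z)\setminus I(Z')\big),$$

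and write $w(Z,z)$ for $w(Z,\{z\})$. There are three rules.

- **(a)** If $I(Z_1)\subset I(Z)$, in particular if $Z\subset Z_1$, then $w(Z_1,Z')\le w(Z,Z')$.
- **(b)** $w(Z,Z'\cup Z'')\le w(Z,Z')+\min\{w(Z,Z''),\,w(Z',Z'')\}$. In particular, $w(Z,Z')\le\sum_{z\in Z'}w(Z,z)$ for finite $Z'$.
- **(c)** If $Z''\subset Z'$, then $w(Z,Z'')\le2w(Z,Z')$.

Rules (a) and (c) are the two inequalities in (2). For (b), split $I(Z)\setminus I(Z'\cup Z'')$ into $I(Z)\setminus I(Z')$ and $I(Z\cup Z')\setminus I(Z'')$, and apply (a).

A *flat* is an affine subspace $A$ of $\mathbb F^s$. For a finite extension $\mathbb K$ of $\mathbb F$, let $A_{\mathbb K}$ be its affine hull in $\mathbb K^s$. Since $D<Q$, we have $I(A)=I(A_{\mathbb K})$.

**Lemma 2.1.** *Let $A$ be a flat and $z\in A$. Let $S$ be the $\mathbb K$-affine hull of $d+1$ independent uniform points of $A_{\mathbb K}$. Then*

$$\mathbb E\,w(S,z)\le\frac{4\,Q^{d+1}}{|\mathbb K|} .$$

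**Proof.** Take independent uniform points $y_0,\dots,y_d\in A_{\mathbb K}$ and define the affine map

$$\varphi:\mathbb K^{d+1}\to A_{\mathbb K},\qquad\varphi(u,v)=y_0+\sum_{i=1}^du_i(y_i-y_0)+v(z-y_0).$$

Its range contains $z$. Let $S_\theta$ be the image of the hyperplane $\{L_\theta=0\}$. A polynomial $f\in G$ vanishes on $S_\theta$ if and only if $L_\theta$ divides $f\circ\varphi$. It vanishes on the range of $\varphi$ if and only if $f\circ\varphi=0$. For fixed $y_0,\dots,y_d$, Lemma 1.3 with $\rho f=f\circ\varphi$ and rule (c) give

$$\mathbb E_\theta\,w(S_\theta,z)\le2Q^{d+1}/|\mathbb K| .$$

The set $S_\theta$ is the affine hull of the points

$$(1-\theta_0)y_0+\theta_0z,\qquad y_i+(\theta_0+\theta_i)(z-y_0)\quad(1\le i\le d).$$

For every fixed $\theta$ with $\theta_0\ne1$, these points are independent and uniform in $A_{\mathbb K}$, so $S_\theta$ has the law of $S$. At least half of all $\theta$ satisfy $\theta_0\ne1$, and the assertion follows. $\square$

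We apply this lemma to two different extensions. An extension of large degree shows that every flat is controlled by a small subset, whose size is bounded independently of $s$. The subset may depend on $\kappa$.

**Lemma 2.2.** *Every flat $A$ contains a set $Z$ with $|Z|\le Q^{d+1}$ and $w(Z,A)\le4Q^{-2}$.*

**Proof.** Let $\mathbb K=\mathbb F(\gamma)$ have degree $e$. By (b) and Lemma 2.1,

$$\mathbb E\,w(S,A)\le Q^s\cdot4Q^{d+1-e}=4Q^{-2}.$$

Fix $S$ with $w(S,A)\le4Q^{-2}$, and write $S=\psi(\mathbb K^d)$ with an affine map $\psi$.

Every $y\in A_{\mathbb K}$ has the form $y=a_0+a_1\gamma+\dots+a_{e-1}\gamma^{e-1}$ with $a_0\in A$ and $a_1,\dots,a_{e-1}\in A-A$. The curve $c_y(t)=\sum_ia_it^i$ maps $\mathbb F$ into $A$ and satisfies $c_y(\gamma)=y$. Put

$$Z=\bigcup_{u\in\mathbb F^d}c_{\psi(u)}(\mathbb F).$$

Let $f\in I(Z)$ and $u\in\mathbb F^d$. The polynomial $f\circ c_{\psi(u)}$ has $Q$ zeros and degree at most $D(e-1)<Q$. It is therefore zero, and $f(\psi(u))=0$. Thus $f\circ\psi$ vanishes on $\mathbb F^d$, and hence identically. We have shown $I(Z)\subset I(S)$, and (a) completes the proof. $\square$

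An extension of bounded degree allows us to pass from a hyperplane to a single further point. Put

$$h=(d+1)(2d+4).$$

**Lemma 2.3.** *Let $Y$ be a flat of dimension $h+1$ and $z\in Y$. Let $H$ be uniformly distributed among the affine hyperplanes of $Y$ which miss $z$. Then*

$$\mathbb E\,w(H,z)\le8Q^{-d-3}.$$

**Proof.** Let $\mathbb K$ have degree $2d+4$, and let $S\subset Y_{\mathbb K}$ be as in Lemma 2.1. Identify $Y$ with $\mathbb F^{h+1}$. Each of the $d+1$ points spanning $S$ is a $\mathbb K$-linear combination of $2d+4$ vectors of $\mathbb F^{h+1}$. These $h$ vectors lie in a hyperplane. Hence there is an affine hyperplane $H'$ of $Y$ with $S\subset H'_{\mathbb K}$.

Given $S$, choose $H'$ uniformly among all such hyperplanes. Its law is invariant under the affine group of $Y$, so it is uniform on all affine hyperplanes of $Y$. Since $I(H')\subset I(S)$, rule (a) and Lemma 2.1 give $\mathbb E\,w(H',z)\le4Q^{-d-3}$. Finally, $H'$ misses $z$ with probability $1-1/Q\ge1/2$. $\square$

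In the next lemma the codimension is proportional to the dimension, but only $Q^{h+1}$ parallel classes are used.

**Lemma 2.4.** *Let $A$ be a flat of dimension $a\ge h+1$, and put $t=\lfloor a/(h+1)\rfloor$. There is a random flat $A'\subset A$ of dimension $a-t$, taking at most $Q^{t+h+1}$ values and with law independent of $\kappa$, such that*

$$\mathbb E\,w(A',A)\le12\,Q^{-2}.$$

**Proof.** Choose affine coordinates in which the points of $A$ are pairs $(X,x)$, where $X$ is a $t\times(h+1)$ matrix and $x\in\mathbb F^{a-t(h+1)}$. For independent uniform vectors $b\in\mathbb F^{h+1}\setminus\{0\}$ and $c\in\mathbb F^t$, put

$$A'=\{(X,x):\ Xb=c\}.$$

Fix a point $z=(X,x)\in A$. The vector $\xi=c-Xb$ is uniform and independent of $b$. If $\xi=0$, then $z\in A'$ and $w(A',z)=0$. Condition on a value $\xi\neq0$, and consider the flat

$$Y=\{(X+\xi y^{\mathsf T},x):\ y\in\mathbb F^{h+1}\}.$$

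It has dimension $h+1$ and contains $z$. In the coordinate $y$, the intersection $A'\cap Y$ is given by $y^{\mathsf T}b=1$. As $b$ varies, this is a uniform hyperplane of $Y$ missing $z$. By (a) and Lemma 2.3,

$$\mathbb E\,w(A',z)\le8Q^{-d-3}\qquad\text{for every }z\in A.$$

This estimate is too weak to be summed over $A$, but it can be summed over the set $Z$ of Lemma 2.2. Since $Z\subset A$, rule (b) gives

$$\mathbb E\,w(A',A)\le\sum_{z\in Z}\mathbb E\,w(A',z)+w(Z,A)\le8Q^{-2}+4Q^{-2}.\qquad\square$$

**Proposition 2.5.** *There is $C_2$ such that for every sufficiently large integer $j$ there is an integer $M$ with*

$$M\ge2^{\,j^2-C_2j\log j},\qquad R(M,2^{-j})\le2^{\,j^2+C_2j\log j}.$$

**Proof.** Take $Q=2^j$ and $s=j$, and define $M$ by $|G|=2^M$. Then

$$M\ge\binom{D+s}{s}\ge\Big(\frac Ds\Big)^s\ge\Big(\frac{2^j}{2j(j+d+3)}\Big)^j,$$

which is the first assertion.

Start with $A_0=\mathbb F^s$ and apply Lemma 2.4 repeatedly. This gives random flats $A_0\supset A_1\supset\dots\supset A_J$, where we stop as soon as the dimension is at most $h$. The dimensions are not random. Each step removes at least the fraction $1/(2h+2)$ of the dimension, so $J\le C\log j$. The codimensions add up to at most $s$. Hence $A_J$ takes at most $Q^{s+(h+1)J}$ values.

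Since $I(A_0)=\{0\}$, the set $I(A_J)\setminus\{0\}$ is the disjoint union of the sets $I(A_{i+1})\setminus I(A_i)$. Therefore

$$\mathbb E\,\omega\big(I(A_J)\setminus\{0\}\big)\le12\,J\,Q^{-2}$$

for every $\kappa$ with $\|\kappa\|\le1$, and the law of $A_J$ does not depend on $\kappa$.

The flat $A_J$ has at most $m=Q^h$ points, so $I(A_J)$ has index at most $2^{mj}$. Proposition 1.4, with $(h+2)j$ in place of $j$, gives

$$R\big(mj,\,C_1Q^{-2}\big)\le R\big(m(h+2)j,\,C_1Q^{-2}\big)\le2^{Cj\log j}.$$

By Lemma 1.2,

$$R\big(M,\ (12J+C_1)Q^{-2}\big)\le Q^{s+(h+1)J}\,2^{Cj\log j}\le2^{\,j^2+C_2j\log j}.$$

For large $j$ we have $12J+C_1\le Q$, and the proof is complete. $\square$

## 3. Examples

It remains to turn peaks into operators.

**Lemma 3.1.** *Let $N=2^M$ and $R(M,\varepsilon)\le n$. There is a positive semidefinite $N\times N$ matrix $P$ with unit diagonal and rank at most $n$ such that*

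$$\nu(P-Id:\ell_p^N\to\ell_p^N)\le\varepsilon N,\qquad\pi_p(P-Id:\ell_{p'}^N\to\ell_\infty^N)\le\varepsilon N^{1/p}.$$

**Proof.** Let $\Phi$ be an $\varepsilon$-peak on $G=\mathbb F_2^M$ with at most $n$ characters, and put $P=(\Phi(x+y))_{x,y}$. This is a convex combination of at most $n$ matrices $(\chi(x)\chi(y))_{x,y}$. So only the two norm estimates need proof.

Write $Z=P-Id$, and let $\tau_x$ denote translation by $x$. For any matrix $A$, the mean $\bar A=N^{-1}\sum_x\tau_xA\tau_x$ is convolution with some $\kappa$. Since $Z$ commutes with translations,

$$|\operatorname{tr}(ZA)|=|\operatorname{tr}(Z\bar A)|=N\Big|\sum_{x\ne0}\kappa(x)\Phi(x)\Big|\le\varepsilon N\|\kappa\| .\tag4$$

As $\|\kappa\|\le\|A:\ell_p^N\to\ell_p^N\|$, the first estimate follows.

Now let $f_1,\dots,f_k\in\ell_{p'}^N$ satisfy $\|\sum b_if_i\|_{p'}\le\|b\|_{p'}$ for all $b$. Choose points $y_i\in G$ and scalars $a_i$ with $\|a\|_{p'}=1$ such that

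$$\Big(\sum_i\|Zf_i\|_\infty^p\Big)^{1/p}=\sum_ia_i\,(Zf_i)(y_i).$$

The right side equals $\operatorname{tr}(ZA)$ for the operator $Ag=\sum_ia_ig(y_i)f_i$. For this operator,

$$\|\bar Ag\|_{p'}^{p'}\le\frac1N\sum_x\|A\tau_xg\|_{p'}^{p'}\le\frac1N\sum_x\sum_i|a_i|^{p'}|g(y_i+x)|^{p'}=\frac1N\|g\|_{p'}^{p'} .$$

Thus $\|\kappa\|\le N^{-1/p'}$, and (4) gives the second estimate. $\square$

**Proof of Theorem 4.** Let $j$ be the largest integer with $j^2+C_2j\log j\le\log_2n$. Then $j/\sqrt{\log_2n}\to1$, so $2^{-j}\le\varepsilon_n$ for large $n$. By maximality, $\log_2n\le j^2+Cj\log j$. The number $M$ of Proposition 2.5 therefore satisfies

$$R(M,\varepsilon_n)\le n,\qquad M\ge n\,\exp\big(-C\sqrt{\log n}\,\log\log n\big).$$

Apply Lemma 3.1. $\square$

**Proof of Theorem 1.** Take $P$ from Theorem 4 and let $T=P:\ell_{p'}^N\to\ell_\infty^N$. Testing on the unit vectors gives $\pi_p(T)\ge N^{1/p}$. The identity from $\ell_{p'}^N$ to $\ell_\infty^N$ has norm one, so

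$$\pi_p^k(T)\le\pi_p(P-Id)+\pi_p^k(Id)\le\varepsilon_nN^{1/p}+k^{1/p}.$$

This is at most $2\varepsilon_n\pi_p(T)$ for $k\le\varepsilon_n^pN$. The factor $\varepsilon_n^p$ is absorbed by increasing $c$. $\square$

**Proof of Theorem 2.** Take $P$ from Theorem 4 and let $E$ be its range. Regard $\ell_p^N$ as a subspace of $L_p$ which is the range of a projection of norm one. Suppose that an operator on $L_p$ of rank at most $k$ and norm at most $K$ fixes $E$. Its compression $U$ to $\ell_p^N$ has the same three properties. Thus $UP=P$. Also $|\operatorname{tr}U|\le Kk$, because $U$ has at most $k$ nonzero eigenvalues, each of modulus at most $K$. Hence

$$N=\operatorname{tr}(UP)\le|\operatorname{tr}U|+|\operatorname{tr}(U(P-Id))|\le Kk+K\varepsilon_nN .$$

For $K\le(2\varepsilon_n)^{-1}$ this gives $k\ge N/(2K)\ge\varepsilon_nN$, and again we increase $c$. The limit follows by combining this with the upper bound from [PR] quoted in the introduction. $\square$

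**Proof of Theorem 3.** We use Proposition 1.4 and Lemma 3.1 with the exponent $q$ in place of $p$. Put $m=\lfloor r/2\rfloor$ and $b=C_1\log\log(m+16)$. For large $n$, let $Q$ be the largest power of $2$ with $Q^b\le n$. We obtain a matrix $P$ of size $N=Q^m$ and rank at most $n$, with $\varepsilon=C_1m/Q$.

For $T=P:\ell_{q'}^N\to\ell_\infty^N$, the unit vectors give $\pi_{pq}(T)\ge N^{1/p}$. Since $\pi_{pq}\le\pi_q$ and $N^{1/r}\le Q^{1/2}$,

$$\pi_{pq}^k(T)\le\varepsilon N^{1/q}+k^{1/p}\le C_1m\,Q^{-1/2}N^{1/p}+k^{1/p}.$$

Now $Q\to\infty$ as $n\to\infty$. So $(*)$ implies, for large $n$,

$$k_n\ge(2c)^{-p}N\ge(2c)^{-p}\,2^{-m}\,n^{m/b}.$$

Finally, $m/b\ge c_q\,r/\log\log r$. $\square$

**Remark 3.2.** The space $E$ in the proof of Theorem 2 is spanned by at most $n$ Walsh functions, so the result holds in the translation invariant setting of [B]. It also follows that every $K$-complemented subspace of $L_p$ containing $E$ has dimension at least $N_c(n)$, for $K\le(2\varepsilon_n)^{-1}$.

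**Remark 3.3.** We do not decide whether $\exp(n^{1-o(1)})$ can be replaced by $\exp(cn)$ in Theorems 1 and 2 when the comparison constant is fixed. Nor do we know whether the factor $\log\log r$ in Theorem 3 can be removed.
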